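\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\cone}{\mathbf{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\hT}{\widehat T}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Anisotropic spaces for diffeomorphisms without hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the essential spectral radius of transfer operators for maps that are not assumed to be hyperbolic. On the bundle of tangent $k$-planes of a compact manifold, we construct anisotropic Banach spaces which depend neither on the map nor on the weight. The transfer operators of every $C^r$ local diffeomorphism $T$ act on them, with essential spectral radius at most a variational expression times Yomdin's factor $e^{kR(T)/r}$. This factor cannot be removed in general. It disappears when there is an invariant cone field, so that the bound of Baladi and Tsujii for hyperbolic sets holds for all dominated splittings. We also obtain a spectral gap on our spaces for entropy-hyperbolic $C^\infty$ diffeomorphisms.
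\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a $C^\infty$ Riemannian manifold of dimension $d\ge2$, without boundary, and let $T:X\to X$ be a local diffeomorphism of class $C^r$, with $r>1$. Suppose for a moment that $T$ is invertible and that the weight $g$ is supported in an isolating neighborhood of a hyperbolic set. For $q<0<p$ with $p-q<r-1$, Baladi and Tsujii \cite{BT1} constructed spaces of distributions on which the essential spectral radius $r_{ess}$ of $u\mapsto g\cdot u\circ T$ is at most an explicit number $R^{p,q,t}$, where $1<t\le\infty$. In \cite{BT2} they lowered this, for basic sets, to a variational expression $Q^{p,q}\le\inf_tR^{p,q,t}$. In this paper we remove the hyperbolicity assumption, keeping the variational bound and the whole range of $p$ and $q$.

In the absence of an unstable bundle, we let the tangent plane be a variable. Fix $1\le k\le d-1$, let $\pi:\G\to X$ be the bundle of $k$-planes in $TX$, and put $\hT(x,E)=(Tx,DT_xE)$. For complex functions $g$ and $u$ on $\G$, set
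\[
\LL_{T,g}u=g\cdot u\circ\hT,\qquad g^{(m)}=\prod_{j=0}^{m-1}g\circ\hT^j .
\]
This is the usual operator when $g$ and $u$ do not depend on $E$. For $s>0$, let $\CC^s$ be the space of functions on $\G$ which are $C^\infty$ in $E$ and whose derivatives in $E$ of every order are $C^s$ in $(x,E)$. Composition with $\hT$ preserves $\CC^s$ if $s\le r-1$.

Let $J(x,E)=|\det DT_x|_E|$. We measure the growth across $E$ and the contraction along $E$ by
\[
a_m(x,E)=\bigl\|DT^m_x:T_xX/E\to T_{T^mx}X/DT^m_xE\bigr\|,\qquad
b_m(x,E)=\bigl\|(DT^m_x|_E)^{-1}\bigr\| .
\]
With $r_0=\min\{1,r-1\}$, we put
\begin{equation}\label{lambda}
\beta_m=b_m\max\{1,a_mb_m\}^{1/r_0},\qquad
\lambda_m=\max\bigl\{a_m^p,\ \beta_m^{-q},\ a_m^p\beta_m^{p-q}\bigr\}.
\end{equation}
These sequences are submultiplicative over $\hT$. Where $a_mb_m\le1$, we have $\lambda_m=\max\{a_m^p,b_m^{|q|}\}$, which is the local exponent of \cite{BT1}. Define
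\begin{equation}\label{Q}
Q^{p,q}(\hT,g)=\exp\sup_\mu\Bigl\{h_{\pi_*\mu}(T)+\int\log\frac{|g|}{J}\,d\mu+\lim_{m\to\infty}\frac1m\int\log\lambda_m\,d\mu\Bigr\},
\end{equation}
where $\mu$ ranges over the ergodic $\hT$-invariant probability measures on $\supp g$. Finally, let $R(T)=\lim_m\frac1m\log^+\sup\|DT^m\|$. Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be compact, let $r\ge2$ be an integer, and let $q<0<p$ satisfy $p-q<r-1$. There is a Banach space $\BB^{p,q,r}(\G)$ of distributions on $\G$ with the following property. For every $C^r$ local diffeomorphism $T$ and every $g\in\CC^\gamma$ with $\gamma>p-q$, the operator $\LL_{T,g}$ extends boundedly to $\BB^{p,q,r}(\G)$, and
\[
r_{ess}\bigl(\LL_{T,g}|_{\BB^{p,q,r}(\G)}\bigr)\le e^{kR(T)/r}\,Q^{p,q}(\hT,g).
\]
The space contains $\CC^s$ for $s>p$, and lies in the dual of $\CC^s$ for $s>|q|$.
\end{theorem}

If $T$ is $C^\infty$, the factor $e^{kR(T)/r}$ can be made as close to $1$ as we wish. In finite smoothness no choice of space removes it, and on surfaces its exponent is optimal:

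\begin{proposition}\label{sharp}
Let $r\ge2$ be an integer, $k=1$ and $\varepsilon>0$. There is a $C^r$ diffeomorphism $T$ of the $2$-torus with $R(T)=1$ and $\lim_{p,q\to0}Q^{p,q}(\hT,J)=1$, such that $r_{ess}(\LL_{T,J})\ge e^{(1-\varepsilon)/r}$ on every Banach space which contains the constants, embeds continuously in the distributions on $\G$, and on which $\LL_{T,J}$ acts boundedly.
\end{proposition}

\smallskip
{\bf Dominated splittings.}
Let $T$ be a diffeomorphism and $V\subset X$ a compact set. Consider, near $V$, a continuous splitting $E_1\oplus E_2$ with $\dim E_1=k$, continuous norms on the two factors, and the cones $\cone_x=\{v_1+v_2:|v_2|\le|v_1|\}$. We call this cone field \emph{invariant on $V$} if $DT_x\cone_x\subset\operatorname{int}\cone_{Tx}\cup\{0\}$ whenever $x,Tx\in V$. Then $\Omega=\bigcap_{m\in\mathbb Z}T^mV$ has a dominated splitting $E^u\oplus E^s$, with $E^u(x)=\bigcap_{m\ge0}DT^m\cone_{T^{-m}x}$. Neither bundle need be expanded or contracted. Conversely, every small neighborhood of a compact invariant set with a dominated splitting carries an invariant cone field. In this situation there is no loss, $r$ can be any real number, and the space lives on $X$.

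\begin{theorem}\label{dom}
Let $T$ be a $C^r$ diffeomorphism, $r>1$, with a cone field invariant on $V$, and let $q<0<p$ satisfy $p-q<r-1$. There is a Banach space $\BB^{p,q}(T,V)$ of distributions on $X$ supported on $V$ such that, for every $C^\gamma$ function $g$ supported on $V$ with $\gamma>p-q$, the operator $u\mapsto g\cdot u\circ T$ extends boundedly to it, with essential spectral radius at most
\[
\exp\sup_\mu\Bigl\{h_\mu(T)+\int\log\frac{|g|}{|\det DT|_{E^u}|}\,d\mu
+\max\bigl\{p\chi_\mu(DT|_{E^s}),\,|q|\chi_\mu(DT^{-1}|_{E^u})\bigr\}\Bigr\}.
\]
Here $\mu$ ranges over the ergodic measures on $\Omega$, and $\chi_\mu$ is the largest Lyapunov exponent. The space contains the $C^s$ functions supported on $V$ for $s>p$, and lies in the dual of $C^s$ for $s>|q|$.
\end{theorem}

When $\Omega$ is a hyperbolic basic set, this is exactly the bound of \cite[Theorem 1.1]{BT2}. (As in \cite[\S8]{BT1}, we work on a neighborhood which carries cones.)

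\smallskip
{\bf Spectral gaps without cones.}
Formula (\ref{Q}) credits a measure with its full entropy even if it is carried by contracted planes. A finer count gives a spectral gap on the spaces of Theorem~\ref{main}. Following Buzzi \cite{Bz2}, let $h^j(T)$ be the supremum of the topological entropies of the images of $C^\infty$ maps $[0,1]^j\to X$.

\begin{theorem}\label{gap}
Let $T$ be a $C^\infty$ diffeomorphism of a compact manifold $X$, and let $\varphi:X\to\R$ be a H\"older function whose topological pressure satisfies
\begin{equation}\label{EH}
P_{top}(\varphi)-\max\varphi>\max\bigl\{h^{k-1}(T),\,h^{d-k-1}(T^{-1})\bigr\}.
\end{equation}
Put $g=Je^{\varphi\circ\pi}$. For each small $p>0$ and all large enough $r$, the operator $\LL_{T,g}$ on $\BB^{p,-p,r}(\G)$ has spectral radius $e^{P_{top}(\varphi)}$, and its essential spectral radius is strictly smaller.
\end{theorem}

For $\varphi=0$, condition (\ref{EH}) holds for the entropy-hyperbolic diffeomorphisms of \cite{Bz2}. On a surface it only asks for positive topological entropy.

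\smallskip
{\bf Organization of the paper.}
In Section~\ref{norms} we attach a norm to any suitable family of measures on $\G$, which we call a gauge. Section~\ref{change} treats changes of variables. In Section~\ref{LY} we prove a Lasota-Yorke inequality, which bounds $r_{ess}$ by the growth of a positive operator. Two choices of gauge then give Theorems~\ref{main} and~\ref{dom} in Section~\ref{proofs}. Theorem~\ref{gap} is proved in Section~\ref{gapsec}, and Proposition~\ref{sharp} in the appendix.

\smallskip
{\bf Comments.}
Anisotropic spaces for hyperbolic maps of finite smoothness go back to Blank, Keller and Liverani \cite{BKL}, followed by \cite{GL1,BT1}. The bound of \cite{BT2} matches Kitaev's radius for dynamical determinants \cite{Ki}, and it is the best general estimate we have found in the literature; see \cite{Ba,BC}. Beyond uniform hyperbolicity, anisotropic spaces have been used for particular partially hyperbolic systems, as in \cite{TZ}. For $C^\infty$ surface diffeomorphisms, Buzzi, Crovisier and Sarig \cite{BCS2} obtained a spectral gap on symbolic models, and Luo and Yang \cite{LY} treated potentials. Theorem~\ref{gap} concerns instead the operator on a fixed space of distributions.

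Several ingredients below are borrowed. Testing derivatives along disks, and weights on the Grassmann bundle, come from Gou\"ezel and Liverani \cite{GL1,GL2}. The H\"older comparison of nearby disks comes from Demers and Liverani \cite{DL}, and the use of $L^1$ norms on leaves from \cite{BT2}. Defining a norm through majorants is in the spirit of Haj\l asz \cite{Ha}. Section~\ref{gapsec} uses the principle that contraction of a disk costs entropy, which \cite{BCS1} exploits for curves. What replaces hyperbolicity is a variable scale: a piece of disk which is bent or contracted is moved to a smaller box, where it is flat again, and the price of the move is $\lambda_m$.

\section{Definition of the anisotropic norms}\label{norms}

Write $s>0$ as $s=j+s'$, with $j$ an integer and $0<s'\le1$. On a convex set, $[\phi]_s$ denotes the $s'$-H\"older constant of $D^j\phi$, and $\|\phi\|_{C^s}$ is the maximum of $[\phi]_s$ and of the sup norms of $D^i\phi$, $i\le j$. We use the standard estimates for products, compositions and inverses, and the interpolation inequalities \cite[Appendix A]{Ho}.

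Fix a real $r>1$ and $q<0<p$ with $p-q<r-1$. Write $p=\ell+\theta$, with $\ell$ an integer and $0<\theta\le1$, and note that $\theta\le r_0$. We may always assume $\gamma\le r-1$. Fix also a compact set $K\subset\G$ and a relatively compact open set $U\supset K$. Let $\DD$ be the space of functions supported on $K$ which belong to $\CC^s$ for some $s>p$.

Points of $\R^k\times\R^{d-k}$ are written $(y,z)$, and a linear map $S:\R^k\to\R^{d-k}$ stands for its graph. Put $I=[-1,1]^k$. By a \emph{graph} we mean a $C^r$ map $f:2I\to\R^{d-k}$ with $\|f\|_{C^r}\le1$. Its lift is $\hat f(y)=(y,f(y),Df(y))$. For a multi-index $\alpha$ in the variables $(y,z,S)$, let $[\alpha]$ be the number of derivatives in $y$ or $z$. A \emph{test vector} $\Phi=(\Phi_\alpha)$ is a family of functions on $\R^k$ supported in $I$, indexed by the multi-indices in $(z,S)$ only, with $|\alpha|\le\ell$. We set
\[
\|\Phi\|_s=\max_\alpha\|\Phi_\alpha\|_{C^{s+[\alpha]}},\qquad
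\langle v;f,\Phi\rangle=\sum_\alpha\int\Phi_\alpha(y)\,(\partial^\alpha v)(\hat f(y))\,dy .
\]

Let $\eta,\delta_0\in(0,1]$. A \emph{box} of scale $\delta\in(0,\delta_0]$ is a chart
\[
\kappa(y,z)=\exp_x\iota(\delta y,\eta\delta z),
\]
where the frame $\iota:\R^d\to T_xX$ is an isometry. Its \emph{center} is $(x,\iota(\R^k\times0))$, and it is a \emph{unit box} if $\delta=\delta_0$. It induces a chart $\hat\kappa(y,z,S)$ of $\G$. The \emph{range} of the box is the image under $\hat\kappa$ of $\{y\in2I,\ |z|\le2,\ \|S\|\le2\}$, a set of diameter $O(\eta+\delta)$. We take $\delta_0$ small compared with the injectivity radius, and $\eta,\delta_0$ so small that a range which meets $K$ lies in $U$. Only boxes with range in $U$ are used. For a bounded Borel function $H\ge0$ on $U$, put
\[
\EE_{\kappa,f}(H)=\delta^{\,q}\int_{2I}H\bigl(\hat\kappa\hat f(y)\bigr)\,dy .
\]

A set $\YY$ of Borel measures on $U$ defines $\|H\|_\YY=\sup_{\nu\in\YY}\int H\,d\nu$. We call $\YY$ a \emph{gauge} if $\|1\|_\YY<\infty$ and if, for each choice of $\eta$ and $\delta_0$, there is $C$ such that
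\begin{equation}\label{gauge}
\EE_{\kappa,f}(H)\le C\|H\|_\YY\quad\text{for all unit boxes $\kappa$, all graphs $f$ and all $H$.}
\end{equation}

Let $u\in\DD$ and write $u_\kappa=u\circ\hat\kappa$. We call $H'$ a \emph{first majorant} and $H''$ a \emph{second majorant} of $u$ if, for all boxes, graphs and test vectors,
\begin{align}
|\langle u_\kappa;f,\Phi\rangle|&\le\|\Phi\|_{|q|}\,\EE_{\kappa,f}(H'),\label{m1}\\
|\langle u_\kappa;\tilde f,\Phi\rangle-\langle u_\kappa;f,\Phi\rangle|
&\le\|\tilde f-f\|_{C^{r-1}}^\theta\|\Phi\|_{|q|+\theta}\,(\EE_{\kappa,f}+\EE_{\kappa,\tilde f})(H'').\label{m2}
\end{align}
Let $\|u\|'=\inf\|H'\|_\YY$ and $\|u\|''=\inf\|H''\|_\YY$, over all majorants, and put $\|u\|=\|u\|'+\|u\|''$. These are seminorms, since majorants can be added.

\begin{lemma}\label{basic}
We have $\|u\|<\infty$ on $\DD$. For $s>|q|$ there is a continuous seminorm $C(\cdot)$ on $\CC^s$ such that $|\int_\G u\psi|\le C(\psi)\|u\|'$.
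\end{lemma}

\begin{proof}
For $|\alpha|\le\ell$, the function $\partial^\alpha u_\kappa$ is bounded, $\theta$-H\"older in $z$ and Lipschitz in $S$, uniformly in $\kappa$. Interpolation gives $\|D\tilde f-Df\|_\infty\le C\|\tilde f-f\|_{C^{r-1}}^{r_0}$. Since $\theta\le r_0$ and $\EE_{\kappa,f}(1)\ge1$, large constants are majorants.

The lifts of the small affine graphs $z_0+Sy$ foliate a neighborhood of the center of a unit box. The second claim thus follows from a partition of unity, Fubini's theorem, (\ref{m1}) and (\ref{gauge}).
\end{proof}

So the completion of $\DD$ maps continuously to the distributions on $\G$. We define $\BB(K,\YY)$ as its quotient by the kernel $\mathcal N$ of this map. It is a Banach space of distributions in which $\DD$ is dense. By mollification, $\mathcal N$ annihilates $\CC^s$ for all $s>|q|$, so $\BB(K,\YY)$ lies in the dual of these spaces.

\section{Changes of variables}\label{change}

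Given graphs $f\ne\tilde f$, put
\begin{equation}\label{segment}
\epsilon=\|\tilde f-f\|_{C^{r-1}},\qquad f_t=f+t(\tilde f-f)/\epsilon\quad(0\le t\le\epsilon).
\end{equation}
The map $(t,y)\mapsto f_t(y)$ has uniformly bounded $C^r$ norm. Indeed, if $r=j+s'$ as above, interpolation gives $\|D^j(\tilde f-f)\|_\infty\le C\epsilon^{s'}$, so $D^jf_t$ is $s'$-H\"older in $t$. The other bounds are immediate. Conversely, for $s>0$ and a function $\phi$ on $[0,\epsilon]\times2I$,
\begin{equation}\label{slab}
\|\phi(\epsilon,\cdot)-\phi(0,\cdot)\|_{C^s}\le C\epsilon^\theta\|\phi\|_{C^{s+\theta}} .
\end{equation}
To see this, note that the difference is $O(\epsilon)$ in $C^{s+\theta-1}$ if $s+\theta>1$, and $O(\epsilon^{s+\theta})$ in $C^0$ otherwise. Then interpolate with $C^{s+\theta}$.

In the next lemma, $f_t$ is as in (\ref{segment}) or is a single graph. We are given a $C^r$ diffeomorphism $F$ from $2I\times\{|z|\le2\}$ onto its image, such that
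\begin{equation}\label{transform}
F\bigl(\vartheta_t(y),f_t(\vartheta_t(y))\bigr)=(y,f'_t(y))\qquad(y\in2I),
\end{equation}
where $\vartheta_t:2I\to2I$ and $f'_t$ are $C^r$ in $(t,y)$. We are also given $\Gamma(y,z,S)$ of class $\CC^\gamma$. Constants may depend on bounds for the norms of $F$, $\vartheta$, $f'$ and $\Gamma$.

\begin{lemma}\label{cv}
To each test vector $\Phi$ supported in $\bigcap_t\vartheta_t(I)$ there correspond test vectors $\Phi'_t$ with $\langle\Gamma\cdot v\circ\widehat F;f_t,\Phi\rangle=\langle v;f'_t,\Phi'_t\rangle$ for all $v\in\bigcup_{s>p}\CC^s$. For $s\in\{|q|,|q|+\theta\}$ they have the following properties.
\begin{enumerate}
\item $\|\Phi'_t\|_s\le C\|\Phi\|_s$, and $\|\Phi'_\epsilon-\Phi'_0\|_{|q|}\le C\epsilon^\theta\|\Phi\|_{|q|+\theta}$.
\item Suppose that $\Gamma$ is $o(1)$-close in $\CC^\gamma$ to a constant $\Gamma_0$, and that $F$ is $o(1)$-close in $C^r$ to an affine map with linear part $\left(\begin{smallmatrix}B_1&0\\ {*}&B_2\end{smallmatrix}\right)$. Then
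\[
\bigl\|\Phi'_t-\Gamma_0|\det B_1|^{-1}(\mathbf M\Phi)\circ\vartheta_t\bigr\|_s=o(1)\|\Phi\|_s .
\]
Here $\mathbf M$ is a constant matrix which preserves each block of components with given $|\alpha|$ and $[\alpha]$, and has norm at most $C\|B_2\|^{|\alpha|}\|B_1^{-1}\|^{|\alpha|-[\alpha]}$ there, with $C=C(d,\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near the lifted graphs, the $S$-component of $\widehat F$ is
\[
(\partial_yF_2+\partial_zF_2\,S)(\partial_yF_1+\partial_zF_1\,S)^{-1},
\]
which is of class $\CC^{r-1}$. By induction on $|\alpha|$,
\[
\partial^\alpha(\Gamma\cdot v\circ\widehat F)=\sum_{|\alpha'|\le|\alpha|,\ [\alpha']\le[\alpha]}c_{\alpha\alpha'}\cdot(\partial^{\alpha'}v)\circ\widehat F,
\qquad c_{\alpha\alpha'}\in\CC^{\gamma-[\alpha]+[\alpha']},
\]
where $\alpha'$ may involve $y$. Indeed, a derivative in $S$ costs no regularity and does not change $[\alpha']$. A derivative in $z$ has three possible effects: it falls on a coefficient, or raises $[\alpha']$ and brings a factor of class $C^{r-1}$, or adds an $S$-derivative to $v$ and brings a factor of class $\CC^{r-2}$.

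Insert this in the pairing and substitute $\vartheta_t(y)$ for $y$. The coefficient of $(\partial^{\alpha'}v)\circ\hat f'_t$ is
\[
\phi=|\det D\vartheta_t|\cdot\sum_\alpha\bigl(\Phi_\alpha\cdot c_{\alpha\alpha'}\circ\hat f_t\bigr)\circ\vartheta_t .
\]
Since $s+[\alpha]\le p-q<\gamma$, its $C^{s+[\alpha']}$ norm in $(t,y)$ is at most $C\|\Phi\|_s$. We remove the $y$-derivatives from $\alpha'$ one at a time, using
\[
\int\phi\,(\partial_{y_i}w)\circ\hat f'_t
=-\int\Bigl(\partial_i\phi\cdot w+\phi\,\partial_if'_t\cdot\partial_zw+\phi\,\partial_iDf'_t\cdot\partial_Sw\Bigr),
\]
with $w$ and its derivatives evaluated at $\hat f'_t(y)$. The middle term keeps both $[\alpha']$ and the regularity of $\phi$. In the other two terms, both drop by one. This yields $\Phi'_t$, with bounds that hold jointly in $(t,y)$. So (1) follows from (\ref{slab}).

If $F$ is the affine map of (2) and $\Gamma=\Gamma_0$, then $\widehat F$ is affine, with derivative $B_2$ in the $z$ direction and $S\mapsto B_2SB_1^{-1}$ in the $S$ direction. The $c_{\alpha\alpha'}$ are then the entries of $\Gamma_0\mathbf M$, and no $y$-derivative occurs. In general the $c_{\alpha\alpha'}$ differ from these constants by $o(1)$ in their classes, and $|\det D\vartheta_t|=|\det B_1|^{-1}+o(1)$ in $C^{r-1}$. This gives (2).
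\end{proof}

For the second majorant we shall use the identity
\begin{equation}\label{split}
\langle v;f'_\epsilon,\Phi'_\epsilon\rangle-\langle v;f'_0,\Phi'_0\rangle
=\bigl(\langle v;f'_\epsilon,\Phi'_0\rangle-\langle v;f'_0,\Phi'_0\rangle\bigr)+\langle v;f'_\epsilon,\Phi'_\epsilon-\Phi'_0\rangle .
\end{equation}
Fix a $C^\infty$ function $\varrho\ge0$, supported in $\frac34I$, with $\sum_{i\in\mathbb Z^k}\varrho(\cdot-i)=1$.

\begin{lemma}\label{equiv}
Different choices of $(\eta,\delta_0)$ give equivalent norms $\|\cdot\|$.
\end{lemma}

\begin{proof}
Let $H',H''$ be majorants of $u$ for a second choice. Fix constants $0<\tau_1\ll\tau\ll1$. Given a box $\kappa$ of scale $\delta$ for the first choice and a graph $f$, cut $\Phi$ into the boundedly many pieces $\varrho(y/\tau_1-i)\Phi$. Let $\kappa_i$ be a box for the second choice, with scale $\tau\delta$ and center $\hat\kappa\hat f(\tau_1i)$. We discard it if its range misses $K$. The maps $F=\kappa_i^{-1}\kappa$ and their inverses are bounded in $C^r$, uniformly in $\delta$.

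After magnification by $1/\delta$, the disk defined by $f$ has bounded $C^r$ geometry. In $\kappa_i$ it is therefore given by a map whose $1$-jet vanishes at $0$ and whose $C^r$ norm is $O(\tau^{r_0})\le1/2$. The same holds for $f_t$, up to a $1$-jet of size $O(\epsilon^{r_0})$. So for $\epsilon$ below some $\epsilon_0$ we get graphs $f'_t$ as in (\ref{transform}), with
\[
\|f'_\epsilon-f'_0\|_{C^{r-1}}\le C\epsilon,\qquad \EE_{\kappa_i,f'_t}\le C\EE_{\kappa,f_t}.
\]
The support condition of Lemma~\ref{cv} holds if $\tau_1$ is small. By Lemma~\ref{cv}(1) and (\ref{split}), $CH'$ and $C(H'+H'')$ are majorants for the first choice. (If $\epsilon>\epsilon_0$, bound the two terms in (\ref{m2}) separately.)
\end{proof}

\section{A Lasota-Yorke type inequality}\label{LY}

Put $U_N=\bigcap_{j=0}^N\hT^{-j}U$ and $M_NH=\mathbf 1_{U_N}\cdot H\circ\hT^N$. For a bounded function $W\ge0$, let $\Theta_N(W)$ be the least constant such that
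\[
\|W\cdot M_NH\|_\YY\le\Theta_N(W)\,\|H\|_\YY\quad\text{for all }H .
\]

\begin{theorem}\label{abstract}
Let $\YY$ be a gauge, and let $T$ be a $C^r$ local diffeomorphism with $\Theta_N(1)<\infty$ for all $N$. Let $g\in\CC^\gamma$ be supported on $K$, with $\gamma>p-q$, and put $W_N=|g^{(N)}|\lambda_N$. Then $\LL=\LL_{T,g}$ extends boundedly to $\BB(K,\YY)$, and
\[
r_{ess}(\LL)\le\liminf_{N\to\infty}\Theta_N(W_N)^{1/N}.
\]
\end{theorem}

\begin{proof}
Fix $N\ge1$. Constants $C$ and $c_0$ depend only on $d,r,p,q$. We choose, in this order, a small $\eta$, a small $\delta_0$, a fine finite net in the set of unit boxes, and a small $\epsilon_0$. We write $o(1)$ for quantities which these choices make uniformly as small as we wish. Constants $C'$ may depend on all these data.

Let $\mathcal S$ be the finite set of test vectors having one nonzero component, equal to $\varrho$ times a monomial of degree less than $r$. The weak seminorm is
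\[
|u|=\sup\bigl\{|\langle u_\kappa;f,\Phi\rangle|:\ \kappa\text{ in the net},\ \Phi\in\mathcal S,\ f\text{ a graph}\bigr\}.
\]
By (\ref{gauge}), $|u|\le C'\|u\|'$. Let $H',H''$ be majorants of $u\in\DD$. In Steps 1--4 we show that
\begin{equation}\label{newmaj}
\begin{gathered}
(CW_N+o(1))\,M_NH'+C'|u|,\\
(CW_N+o(1))\,M_NH''+C'M_NH'+C'\|u\|'
\end{gathered}
\end{equation}
are a first and a second majorant of $\LL^Nu$. For pairs of graphs with $\epsilon>\epsilon_0$, the second assertion follows from the first. So we consider a box $\kappa$ of scale $\delta$ and center $\xi$, and either one graph $f$ or a family (\ref{segment}) with $\epsilon\le\epsilon_0$. We may assume that the range of $\kappa$ meets $\bigcap_{j=0}^N\hT^{-j}K$, which contains $\supp\LL^Nu$. The range then lies in $U_N$.

\smallskip
\emph{Step 1: the new boxes.} Let $a,b,\beta,\lambda,\Gamma_0$ be the values of $a_N,b_N,\beta_N,\lambda_N,g^{(N)}$ at $\xi$. In the frame of $\kappa$ and a frame $\iota'$ adapted to $\hT^N\xi$, the derivative of $T^N$ is $\left(\begin{smallmatrix}A_1&*\\0&A_2\end{smallmatrix}\right)$, with $\|A_1^{-1}\|=b$ and $\|A_2\|=a$. For a small $c_0$, put
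\[
\tau=\min\{c_0/\beta,\ \delta_0/\delta\}.
\]
The numbers $a,b,\tau$ stay in a compact subset of $(0,\infty)$ which depends on $N$. By (\ref{lambda}),
\begin{equation}\label{tau}
\tau b\le c_0,\qquad ab\,(\tau b)^{r_0}\le c_0^{r_0}.
\end{equation}
For $i\in\mathbb Z^k$, put $y_i=\tau A_1^{-1}i$ and $\varrho_i(y)=\varrho(\tau^{-1}A_1(y-y_i))$. We keep the indices for which $\supp\varrho_i$ meets $I$. The sets $y_i+\tau A_1^{-1}(3I)$ then lie in $2I$, and they overlap at most $7^k$ times.

Let $\kappa_i$ be a box of scale $\tau\delta$, with center $\hT^N\hat\kappa\hat f(y_i)$ and frame $o(1)$-close to $\iota'$. Let $\mathsf j_i$ be the affine map tangent to $f$ at $y_i$. Then $F_i=\kappa_i^{-1}T^N\kappa$ satisfies
\begin{equation}\label{model}
F_i(y,z)=\tau^{-1}\bigl(A_1(y-y_i),\,A_2(z-\mathsf j_i(y))\bigr)+o(1)\quad\text{in }C^r .
\end{equation}
Indeed, the nonlinear part of $F_i$ is $O(\delta_0^{r_0}/\eta)$, and $F_i$ vanishes at $(y_i,f(y_i))$. At this point the diagonal blocks of $DF_i$ are $\tau^{-1}A_j+o(1)$, and the upper right block is $O(\eta)$. The lower left block is determined by the fact that the tangent plane of the graph goes to $\R^k\times0$.

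If $\tau\delta=\delta_0$, we replace $\kappa_i$ by a nearest box of the net. This preserves (\ref{model}).

\smallskip
\emph{Step 2: the new graphs.} By (\ref{model}), equation (\ref{transform}) holds for $F_i$, with
\[
\vartheta_{i,t}(y)=y_i+\tau A_1^{-1}y+o(1),\qquad
f_{i,t}=\tau^{-1}A_2\,(f_t-\mathsf j_i)\circ\vartheta_{i,t}+o(1),
\]
the errors being measured in $C^r$ with respect to $(t,y)$. The $1$-jet of $f_t-\mathsf j_i$ at $y_i$ is $O(\epsilon_0^{r_0})=o(1)$. So Taylor's formula and (\ref{tau}) give
\[
\|f_{i,t}\|_{C^r}\le C\tau^{-1}a\,(\tau b)^{1+r_0}+o(1)\le1
\]
if $c_0$ is small. Thus the $f_{i,t}$ are graphs. Since $\partial_t\vartheta_{i,t}=o(1)$ in $C^{r-1}$, we also have
\begin{equation}\label{dist}
\|f_{i,\epsilon}-f_{i,0}\|_{C^{r-1}}\le C(a/\tau)\,\epsilon .
\end{equation}
Put $\Delta=|\det\tau A_1^{-1}|$. As $\hat\kappa_i\hat f_{i,t}=\hT^N\hat\kappa\hat f_t\vartheta_{i,t}$, the bounded overlap yields
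\begin{equation}\label{overlap}
\Delta\sum_i\EE_{\kappa_i,f_{i,t}}(H)\le C\tau^q\,\EE_{\kappa,f_t}(M_NH).
\end{equation}

\smallskip
\emph{Step 3: the new test vectors.} Let $s=|q|$ for the first majorant and $s=|q|+\theta$ for the second, and let $\|\Phi\|_s\le1$. Apply Lemma~\ref{cv} to $F_i$, to $\varrho_i\Phi$ and to $\Gamma=g^{(N)}\circ\hat\kappa=\Gamma_0+o(1)$. We get
\[
\langle(\LL^Nu)_\kappa;f_t,\Phi\rangle=\sum_i\langle u_{\kappa_i};f_{i,t},\Phi_{i,t}\rangle,\qquad
\|\Phi_{i,0}-\Gamma_0\Delta\,\varrho\Psi_i\|_s=o(1),
\]
where $\Psi_i=(\mathbf M\Phi)\circ\vartheta_{i,0}$. The block of $\mathbf M$ containing $\alpha$ has norm at most $C(a/\tau)^{[\alpha]}(ab)^{|\alpha|-[\alpha]}$, and $ab\le a/\tau$. Also, $\vartheta_{i,0}$ is $o(1)$-close to an affine map with Lipschitz constant $\tau b$. Hence
\begin{equation}\label{Psi}
\|\Psi_{i,\alpha}\|_{C^{s+[\alpha]}}\le C(a/\tau)^{|\alpha|},\qquad
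[\Psi_{i,\alpha}]_{s+[\alpha]}\le C(ab)^{|\alpha|}(\tau b)^s .
\end{equation}

\smallskip
\emph{Step 4: summation.} For the second majorant we use (\ref{split}). By Lemma~\ref{cv}(1), (\ref{m1}) and (\ref{overlap}), its last term is accounted for by $C'M_NH'$. The errors $o(1)$ of Step~3 give the terms $o(1)$ in (\ref{newmaj}). It remains to treat the vectors $\Gamma_0\Delta\varrho\Psi_i$.

Consider a part of these vectors, of norm $\|\cdot\|_s$ at most $|\Gamma_0|\Delta w$ for every $i$. Define its \emph{cost} to be $\tau^qw$ for the first majorant, and $\tau^q(a/\tau)^\theta w$ for the second. By (\ref{dist}) and (\ref{overlap}), this part is accounted for by $C|\Gamma_0|$ times its cost times $M_NH'$, respectively $M_NH''$. As $|\Gamma_0|\lambda\le W_N+o(1)$ on the range of $\kappa$, any cost up to $C\lambda$ is allowed.

If $\tau\delta<\delta_0$, then $\tau=c_0/\beta$. By the first bound in (\ref{Psi}), the cost of the whole vector is at most $C\beta^{-q}\max\{1,a\beta\}^p\le C\lambda$.

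If $\tau\delta=\delta_0$, then $\tau\ge1$ and the $\kappa_i$ belong to the net. Split $\Psi_{i,\alpha}$ into its Taylor polynomial at $0$, of degree less than $s+[\alpha]$, and a remainder. By the second bound in (\ref{Psi}), the remainders cost at most $Cb^{|q|}\max\{1,ab\}^p\le C\lambda$. For the first majorant, the polynomial parts contribute at most $C'|u|$. For the second, the polynomial parts with $|\alpha|=\ell$ cost at most $C\tau^q(a/\tau)^p\le Ca^p\le C\lambda$.

Finally, let $\Pi$ be the smooth test vector formed by $\varrho$ times the polynomial parts with $|\alpha|<\ell$. With $v=f_{i,\epsilon}-f_{i,0}$, we have
\[
\langle u_{\kappa_i};f_{i,\epsilon},\Pi\rangle-\langle u_{\kappa_i};f_{i,0},\Pi\rangle
=\int_0^1\langle u_{\kappa_i};f_{i,0}+tv,\Pi^\sharp\rangle\,dt,
\]
where $\Pi^\sharp$ pairs $\Pi_\alpha v$ with $\partial_z\partial^\alpha$ and $\Pi_\alpha Dv$ with $\partial_S\partial^\alpha$. Since $|q|+\ell<r-1$, we have $\|\Pi^\sharp\|_{|q|}\le C'\epsilon$. By (\ref{gauge}), these terms are at most $C'\epsilon^\theta\|u\|'$. This proves (\ref{newmaj}).

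\smallskip
\emph{Step 5: compactness and conclusion.} Let $\varepsilon>0$. Make the above choices so that $o(1)\Theta_N(1)\le\varepsilon$, and put $\|u\|_*=\|u\|'+\varsigma\|u\|''$ with $\varsigma>0$ small. Then (\ref{newmaj}) gives
\begin{equation}\label{eqLY}
\|\LL^Nu\|_*\le\bigl(C\Theta_N(W_N)+2\varepsilon\bigr)\|u\|_*+C'|u| .
\end{equation}
By Lemma~\ref{equiv}, $\|\cdot\|_*$ is equivalent to the original norm. Taking $N=1$, we see that $\LL$ is bounded on the completion of $\DD$.

The set of graphs is totally bounded in $C^{r-1}$. By (\ref{m2}) and (\ref{gauge}), the functionals which define $|u|$ therefore form a totally bounded subset of the dual space. So $C'|u|\le\varepsilon\|u\|_*$ on a closed subspace of finite codimension. For every $m$, the operator $\LL^{Nm}$ then has norm at most $(C\Theta_N(W_N)+3\varepsilon)^m$ on such a subspace. Nussbaum's formula \cite{Nu} gives $r_{ess}(\LL)^N\le C\Theta_N(W_N)+3\varepsilon$. Let $\varepsilon\to0$, and then $N\to\infty$.

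The transpose of $\LL$ sends $C^\infty$ into $\CC^\gamma$, so $\mathcal N$ is invariant. Passing to a closed invariant subspace, or to the quotient by one, does not increase $r_{ess}$. The bound therefore holds on $\BB(K,\YY)$.
\end{proof}

\section{Transfer operators for general maps}\label{proofs}

Let $B_N(x,\epsilon)$ be the set of points $x'$ with $d(T^jx,T^jx')<\epsilon$ for $0\le j\le N$. A finite set $\{\xi_i\}\subset\G$ is \emph{$(N,\epsilon)$-separated} if $\pi\xi_j\notin B_N(\pi\xi_i,\epsilon)$ for $i\ne j$. Let $\Xi\ge0$ be a bounded function on a relatively compact set $Y\subset\G$. Then $Y$ contains an $(N,\epsilon)$-separated set such that
\begin{equation}\label{greedy}
\text{each $\xi\in Y$ satisfies $\pi\xi\in B_N(\pi\xi_i,\epsilon)$ and $\Xi(\xi)\le2\Xi(\xi_i)$ for some $i$.}
\end{equation}
To find it, choose each $\xi_i$ so as to nearly maximize $\Xi$ outside the balls already chosen. We write $S_N$ for Birkhoff sums. By submultiplicativity, along orbits in a compact set,
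\begin{equation}\label{subadd}
\log\lambda_N\le\tfrac1nS_N\log\lambda_n+C_n .
\end{equation}

\begin{lemma}\label{pressure}
Let $g$ be continuous with compact support, and put $\Xi_N=W_N/J^{(N)}$. Let $\Sigma_N$ be the sum of $\Xi_N$ over any $(N,\epsilon)$-separated set. Then $\limsup\Sigma_N^{1/N}\le Q^{p,q}(\hT,g)$.
\end{lemma}

\begin{proof}
Pass to a subsequence which realizes the upper limit. We may assume $\Sigma_N>0$. Let $\nu_N$ give mass $\Xi_N(\xi_i)/\Sigma_N$ to $\xi_i$. We may also assume that $\frac1N\sum_{j<N}\hT^j_*\nu_N$ converges to an invariant measure $\mu$ on $\supp g$. If $\mathcal H$ denotes the Shannon entropy, then
\[
\log\Sigma_N=\mathcal H(\nu_N)+\int\log\Xi_N\,d\nu_N .
\]
Since the points are separated, Misiurewicz's argument \cite[proof of Theorem 9.10]{Wa} gives $\limsup\frac1N\mathcal H(\nu_N)\le h_{\pi_*\mu}(T)$. By (\ref{subadd}) and the upper semicontinuity of $\log|g|$, we have for each $n$
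\[
\limsup\frac1N\int\log\Xi_N\,d\nu_N\le\int\log\frac{|g|}J\,d\mu+\frac1n\int\log\lambda_n\,d\mu .
\]
Let $n\to\infty$, and decompose $\mu$ into ergodic components.
\end{proof}

Suppose now that $X$ is compact, isometrically embedded in a Euclidean space, and that $r$ is an integer. A \emph{$j$-cube of class $r$} is a $C^r$ map $\sigma:[0,1]^j\to X$ whose derivatives of orders $1$ to $r$ have norm at most $1$. It need not be an immersion. We use Yomdin's theorem in the following form (\cite{Yo,Gr}, see also \cite[\S3]{Bz1}).

\smallskip
\noindent{\bf (Y)} \emph{Let $R'>kR(T)/r$. There are $\epsilon>0$ and $C$ such that, for every $k$-cube $\sigma$ of class $r$, every $x$ and every $N$, the set $\sigma^{-1}B_N(x,\epsilon)$ is covered by the images of at most $Ce^{R'N}$ maps $\omega:[0,1]^k\to[0,1]^k$ of class $C^r$, with $\|D\omega\|\le1$, for which $T^N\sigma\omega$ is a $k$-cube of class $r$.}

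\begin{proof}[Proof of Theorem \ref{main}]
Take $K=U=\G$. For a $k$-cube $\sigma$, put $\hat\sigma=(\sigma,\operatorname{Im}D\sigma)$ at the points where the Jacobian $\operatorname{Jac}\sigma$ is nonzero. Let $\nu_\sigma=\hat\sigma_*(\operatorname{Jac}\sigma\,dy)$, and let $\YY$ be the set of these measures. They have mass at most $1$. A graph in a unit box is uniformly immersed and can be cut into boundedly many cubes, so (\ref{gauge}) holds. We put $\BB^{p,q,r}(\G)=\BB(\G,\YY)$. This definition involves neither $T$ nor $g$.

By (Y) and the area formula,
\[
\int_{\pi^{-1}B_N(x,\epsilon)}J^{(N)}H\circ\hT^N\,d\nu_\sigma\le\sum_\omega\int H\,d\nu_{T^N\sigma\omega}\le Ce^{R'N}\|H\|_\YY .
\]
Together with (\ref{greedy}), this gives for each continuous $\Xi\ge0$
\begin{equation}\label{count}
\Theta_N(\Xi J^{(N)})\le Ce^{R'N}\sup\sum_i\Xi(\xi_i),
\end{equation}
where the supremum is over the $(N,\epsilon)$-separated sets contained in the image of a single $\hat\sigma$. In particular $\Theta_N(1)<\infty$. Theorem~\ref{abstract} and Lemma~\ref{pressure} give $r_{ess}\le e^{R'}Q^{p,q}(\hT,g)$ for all $R'>kR(T)/r$.
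\end{proof}

\begin{proof}[Proof of Theorem \ref{dom}]
By compactness, there are a compact neighborhood $V'$ of $V$ and a small $\epsilon>0$ with the following property. If $x,Tx\in V'$, $d(x,x')\le2\epsilon$ and $\exp_x^{-1}x'\in\cone_x$, then $\exp_{Tx}^{-1}Tx'\in\cone_{Tx}$.

Let $O\subset\G$ be the open set of $(x,E)$ with $x\in\operatorname{int}V'$ and $E\subset\operatorname{int}\cone_x\cup\{0\}$. Choose a $C^\infty$ function $\zeta:\G\to[0,1]$, compactly supported in $O$, which equals $1$ at $(x,E_1(x))$ for $x\in V$, and at $\hT(x,E)$ whenever $x,Tx\in V$ and $E\subset\cone_x$. Put $K=\supp\zeta\cap\pi^{-1}V$, and choose $U\supset K$ with compact closure in $O$.

A \emph{plaque} is a Borel subset $Z\subset V'$ of an embedded $C^1$ submanifold of dimension $k$, of diameter at most $2\epsilon$, such that $\exp_x^{-1}x'\in\cone_x$ for all $x,x'\in Z$. In an exponential chart, a plaque is part of a uniformly Lipschitz graph, so its volume is uniformly bounded. Let $\YY$ consist of the volume measures of plaques, lifted to $\G$ by their tangent planes and restricted to $U$. A graph in a unit box with range in $U$ can be cut into boundedly many plaques. Hence $\YY$ is a gauge.

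Let $Z$ be a plaque, and let $Z'$ be the part of $Z\cap B_N(x,\epsilon)$ whose lift lies in $U_N$. By the choice of $\epsilon$, the set $T^NZ'$ is a plaque. So the integral of $J^{(N)}H\circ\hT^N$ over $Z'$ is at most $\|H\|_\YY$. By (\ref{greedy}), $\Theta_N(\Xi J^{(N)})$ is at most twice the supremum of $\sum_i\Xi(\xi_i)$ over the $(N,\epsilon)$-separated subsets of $U$. For the weight $\hat g=\zeta\cdot g\circ\pi$, Theorem~\ref{abstract} and Lemma~\ref{pressure} now give
\[
r_{ess}\bigl(\LL_{T,\hat g}|_{\BB(K,\YY)}\bigr)\le Q^{p,q}(\hT,\hat g).
\]
An invariant measure on $K$ is carried by $\{(x,E^u(x)):x\in\Omega\}$. On this set $a_m$ is comparable to $\|DT^m|_{E^s}\|$, and $a_mb_m\le1$ for large $m$ by domination. Hence $Q^{p,q}(\hT,\hat g)$ is at most the bound in the theorem.

For $u$ supported on $V$, the choice of $\zeta$ gives
\[
\LL_{T,\hat g}(\zeta\cdot u\circ\pi)=\zeta\cdot(g\cdot u\circ T)\circ\pi .
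\]
Let $\BB^{p,q}(T,V)$ be the closure in $\BB(K,\YY)$ of the functions $\zeta\cdot u\circ\pi$, where $u$ is supported on $V$ and is $C^s$ for some $s>p$. It is a closed invariant subspace, independent of $g$. One recovers $u$ by integrating over the fibers and dividing by the fiber integral of $\zeta$, which is positive near $V$. This identifies $\BB^{p,q}(T,V)$ with a space of distributions on $X$ having the stated properties.
\end{proof}

\section{A spectral gap for entropy-hyperbolic diffeomorphisms}\label{gapsec}

We use the following known facts about a $C^\infty$ diffeomorphism of a compact manifold.
\begin{enumerate}
\item[(a)] Given $\varepsilon>0$, if $r$ is large, then for each $\epsilon>0$ and all large $n$, the image of every $j$-cube of class $r$ is covered by $e^{n(h^j(T)+\varepsilon)}$ balls $B_n(x,\epsilon)$ \cite[\S5]{Bz2}.
\item[(b)] An ergodic measure with exponents $\chi_1\ge\dots\ge\chi_d$ has entropy at most $h^j(T)+\sum_{i>j}\chi_i^+$ \cite[\S6]{Bz2}.
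\item[(c)] The entropy is upper semicontinuous \cite{Ne}. Hence equilibrium states exist, and they are the tangent functionals of $P_{top}$ \cite[\S9.5]{Wa}.
\item[(d)] For a hyperbolic ergodic measure of positive entropy, there are horseshoes with the same unstable dimension, whose entropy is almost as large and whose invariant measures are all weakly close to it. This is Katok's theorem, in the form of \cite[\S3.2]{ACW}.
\end{enumerate}
We also use the algebraic lemma \cite{Gr,Bu}. It says that a compact semialgebraic subset of $[0,1]^k$ of dimension at most $j$ is the union of the images of $C$ maps on $[0,1]^j$ whose derivatives of orders $1$ to $r$ are bounded by $1$. Here $C$ depends only on $k$, $r$ and the complexity of the set.

\begin{lemma}\label{thin}
Let $\sigma$ be a $k$-cube of class $r\ge2$, and let $0<\varsigma<1$. Let $Z(\sigma)$ be the set of $y$ such that $|D\sigma(y)v|\le\varsigma$ for some unit vector $v$. Then $\sigma(Z(\sigma))$ lies within distance $C\varsigma$ of the union of the images of at most $C\varsigma^{-k/(r-1)}$ cubes of dimension $k-1$ and class $r$, where $C=C(X,r)$.
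\end{lemma}

\begin{proof}
Cut $[0,1]^k$ into $C\varsigma^{-k/(r-1)}$ subcubes $Y$ of side at most $\varsigma^{1/(r-1)}$. On each one, a Taylor polynomial $\mathsf p$ of degree $r-1$ satisfies $\|D\sigma-D\mathsf p\|\le C_1\varsigma$. For $1\le j\le k$, let $O_j$ be the set of $y\in\operatorname{int}Y$ for which some vector $v$ satisfies
\[
v_j=1,\qquad|v|<2k,\qquad|D\mathsf p(y)v|<2k(C_1+1)\varsigma .
\]
These sets are open and semialgebraic of bounded complexity, and they cover $Z(\sigma)\cap\operatorname{int}Y$.

The conditions on $v$ are convex, so a partition of unity gives a smooth vector field on $O_j$ which satisfies them. Each trajectory reaches $\partial O_j$ within time $1$, since $v_j=1$. Meanwhile $\sigma$ moves by at most $C\varsigma$. So it suffices to parametrize $\partial Y\cup\bigcup_j\partial O_j$, which has dimension at most $k-1$, by the algebraic lemma, then compose with $\sigma$ and subdivide boundedly.
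\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Subtracting a constant from $\varphi$, we assume $P_{top}(\varphi)=0$. For a continuous $\psi:\G\to\R$, put
\[
P_r(\psi)=\lim_{\epsilon\to0}\limsup_{m\to\infty}\frac1m\log\sup\sum_ie^{S_m(\varphi\circ\pi+\psi)(\xi_i)},
\]
where the supremum is over the $(m,\epsilon)$-separated sets in the lift of a single $k$-cube of class $r$. This is nonincreasing in $r$. Its limit $P(\psi)$ is convex and monotone in $\psi$, commutes with adding constants, and is unchanged by adding coboundaries. For $\psi$ defined on $X$,
\begin{equation}\label{Ptop}
P(\psi\circ\pi)\le P_{top}(\varphi+\psi).
\end{equation}

\emph{Step 1: we show that $P(0)=0=\limsup\frac1m\log\int_\G g^{(m)}$.} An ergodic equilibrium state of $\varphi$ has entropy at least $-\max\varphi$. By (\ref{EH}) and (b), applied to $T$ and $T^{-1}$, it has $k$ positive and $d-k$ negative exponents. By (d), there are horseshoes of unstable dimension $k$ on which the pressure of $\varphi$ is arbitrarily close to $0$. For $x$ in such a horseshoe and $\epsilon$ small, integrate $g^{(m)}$ over the planes in the unstable cones above $B_m(x,\epsilon)$. By the volume lemma and bounded distortion \cite{Bo}, the result is at least $C^{-1}e^{S_m\varphi(x)}$. Summing over separated sets, we see that the upper limit is at least $0$.

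On the other hand, foliating $\G$ locally by lifted graphs gives $\int_\G g^{(m)}\le C\Theta_m(g^{(m)})$. By (\ref{count}), the upper limit is at most $P_r(0)+kR(T)/r$ for every $r$, and hence at most $P(0)$. Finally $P(0)\le0$ by (\ref{Ptop}).

\smallskip
\emph{Step 2: tangent measures.} Let $\mathcal M$ be the set of linear functionals $\mu$ on $C^0(\G,\R)$ with $\mu\le P$. It is a nonempty compact set of $\hT$-invariant probability measures. By convexity, the right derivative of $t\mapsto P(t\psi)$ at $0$ is $\max_{\mu\in\mathcal M}\int\psi\,d\mu$. By (\ref{Ptop}) and (c), each $\mu\in\mathcal M$ projects to an equilibrium state. So at $\mu$-almost every point there are $k$ positive and $d-k$ negative exponents.

\smallskip
\emph{Step 3: for $\mu\in\mathcal M$, we show that $\lim\frac1m\log b_m\le0$ almost everywhere.} Put $c=-\max\varphi-h^{k-1}(T)>0$, and let $L\ge2$ bound $\|DT^{\pm1}\|$. Given $\varepsilon>0$, take $r$ as in (a), so large that $kR(T)/r<\varepsilon$ and $2k\log L<(r-1)\varepsilon$. Take $\epsilon$ from (Y) with $R'=\varepsilon$. Then take $n$ large, and put $\varsigma=L^{-2n}$.

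To each $k$-cube $\sigma$ we attach a finite family of maps $\omega$ as in (Y), with $N=n$, and weights $w(\omega)$. We arrange that $\sum_\omega w(\omega)\le e^{5\varepsilon n}$, and that every $y$ lies in the image of some $\omega$ with
\begin{equation}\label{weight}
w(\omega)\ge\exp\bigl(S_n\varphi(\sigma(y))+cn\mathbf 1_{Z(\sigma)}(y)\bigr).
\end{equation}
The family has two parts. First, apply (\ref{greedy}) to $e^{S_n\varphi}$. Apply (Y) to each resulting ball $B_n(x_i,\epsilon)$, and give these maps the weight $2e^{S_n\varphi(x_i)}$. Their total weight is at most $e^{3\varepsilon n}$, because $P_{top}(\varphi)=0$. Second, since $C\varsigma L^n<\epsilon/2$, Lemma~\ref{thin} and (a) cover $\sigma(Z(\sigma))$ by $Ce^{n(h^{k-1}(T)+2\varepsilon)}$ balls $B_n(x,\epsilon)$. Apply (Y) to them, and give these maps the weight $e^{-nh^{k-1}(T)}=e^{n(\max\varphi+c)}$. Their total weight is at most $e^{4\varepsilon n}$.

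We iterate this construction. Let $\xi=\hat\sigma_0(y_0)$ lie on the lift of a cube. Choose successively $\omega_{i+1}$ in the family of $\sigma_i$, satisfying (\ref{weight}) at $y_i$, and a point $y_{i+1}$ with $\omega_{i+1}(y_{i+1})=y_i$. Put $\sigma_{i+1}=T^n\sigma_i\omega_{i+1}$.

Let $M=ln$, with $l\ge1$. If $i\ge l$ and $y_i\notin Z(\sigma_i)$, then each unit vector in the plane $\hT^{in}\xi$ equals $D\sigma_i(y_i)v$ with $|v|<1/\varsigma$. Its image under $DT^{-M}$ is $D(\sigma_{i-l}\omega_{i-l+1}\cdots\omega_i)v$, which has norm less than $1/\varsigma$. Hence $b_M(\hT^{(i-l)n}\xi)<L^{2n}$, and so $b_M<L^{4n}$ at this point and at its next $n-1$ iterates.

Take a continuous $\psi:\G\to[0,c]$ which vanishes where $b_M<L^{4n}$ and equals $c$ where $b_M\ge2L^{4n}$. We have just shown that
\[
S_{mn}\psi(\xi)\le cM+cn\,\#\{i<m:y_i\in Z(\sigma_i)\}.
\]
By (\ref{weight}), it follows that $e^{S_{mn}(\varphi\circ\pi+\psi)(\xi)}\le e^{cM}w(\omega_1)\cdots w(\omega_m)$. The maps $T^j\sigma_0\omega_1\cdots\omega_m$, for $j\le mn$, are $L^n$-Lipschitz. So each sequence $(\omega_1,\dots,\omega_m)$ arises from at most $C(n,\epsilon')$ points of an $(mn,\epsilon')$-separated set. Summing over all sequences, we get $P(\psi)\le P_r(\psi)\le5\varepsilon$.

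Thus $c\,\mu\{b_M\ge2L^{4n}\}\le5\varepsilon$. Letting $l\to\infty$ gives $c\,\mu\{\lim\frac1m\log b_m>0\}\le5\varepsilon$. Since $\varepsilon$ is arbitrary, the claim follows.

\smallskip
\emph{Step 4: conclusion.} For $\mu\in\mathcal M$, the exponents of $DT$ are those on $E$ together with those on $T_xX/E$. By Step 3, none of the former is negative. By Step 2, they are therefore the $k$ positive ones, and the latter are all negative. So $a_m$ and $b_m$ decay exponentially at $\mu$-almost every point.

Let $\psi_n=\frac1n\log\lambda_n$, computed with $p=1$, $q=-1$ and $r_0=1$. For each $\mu\in\mathcal M$, the integrals $\int\psi_n\,d\mu$ decrease along $n=2^j$ to a negative limit. By compactness of $\mathcal M$, one $n$ makes them all negative. By Step 2, $P(p\psi_n)<0$ for all small $p>0$. For the exponents $(p,-p)$, inequality (\ref{subadd}) gives $\lambda_N\le Ce^{pS_N\psi_n}$. If $2p$ is less than the H\"older exponent of $\varphi$, then Theorem~\ref{abstract} and (\ref{count}) give
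\[
r_{ess}(\LL_{T,g})\le\exp\bigl(P_r(p\psi_n)+kR(T)/r\bigr),
\]
which is less than $1$ for large $r$.

By Step 1, the spectral radius is at least $1$. Since $\DD$ is dense in a space of distributions, an eigenvalue with modulus greater than $1$ would be a pole of $\sum_mz^{-m-1}\int\phi\,\LL_{T,g}^mu$ for some bounded functions $u$ and $\phi$. Step~1 excludes this.
\end{proof}

\appendix
\section{The loss in finite smoothness}

The following example adapts the oscillating curves of Margulis described in \cite{Yo}.

\begin{proof}[Proof of Proposition \ref{sharp}]
Fix an integer $l>1/\varepsilon$. On $(\R/2\mathbb Z)^2$, let $T_0$ be the time-one map of the $C^\infty$ system
\[
\dot x=v(x),\qquad\dot y=c(x)w(y).
\]
We require that $v$ and $w$ vanish only at $0$ and $1$. Near $x=0$ we take $v=x$ and $c=-l$, and near $x=1$ we take $v=1-x$ and $c=1$. Finally, $w(y)=y$ near $0$ and $w'(1)=0$.

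Let $I_0\subset(0,1)$ be a compact interval which each orbit of the first coordinate visits at most once. Take smooth bump functions $\zeta_i$ with disjoint supports in $I_0$, equal to $1$ on intervals $I_i$. For rapidly increasing multiples $n_i$ of $l$, put
\[
\phi(x)=\sum_ie^{-n_i}\zeta_i(x)\sin(\omega_ix),\qquad\omega_i=e^{n_i/r}/n_i .
\]
The $i$-th term tends to $0$ in $C^r$ as $n_i\to\infty$, so we can make $\phi$ of class $C^r$. Let $T$ be $T_0$ followed by $(x,y)\mapsto(x,y+\phi(x))$. The ergodic measures of $T$ are carried by four fixed points, with exponents $(1,-l)$, $(1,0)$, $(-1,1)$ and $(-1,0)$. Hence $R(T)=1$, the entropy is zero, and $Q^{p,q}(\hT,J)\to1$ as $p,q\to0$.

Put $c_m=\int_\G\LL_{T,J}^m1$, which is comparable to $\int_X\|DT^m\|$. Consider the horizontal segments, at heights $|y|\le y_0$, whose first coordinate reaches $I_i$ after $n_i/l$ steps. Their images at that time are graphs of $\phi+O(y_0e^{-n_i})$ over $I_i$. For a small fixed $y_0$, these graphs pass at least $C^{-1}|I_i|\omega_i$ times between the heights $\pm e^{-n_i}/2$. After $n_i-C$ more steps, each passage has length at least $C^{-1}$. Integrating in $y$, we get $c_m\ge C^{-1}|I_i|\omega_i$ for $m=n_i(1+1/l)-C$. So, if the $n_i$ grow fast enough,
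\[
\rho:=\limsup c_m^{1/m}\ge e^{l/((l+1)r)}>e^{(1-\varepsilon)/r}.
\]

The map built from the first $i$ terms of $\phi$ is $C^\infty$ and has zero entropy. By (\ref{count}), its sequence $c_m$ grows subexponentially, so $c_m<e^{m/i}$ for some $m\ge i$. This inequality persists if the later $n_j$ are large enough. We can thus arrange that $\liminf c_m^{1/m}\le1$.

Suppose that $r_{ess}(\LL_{T,J})<\rho$ on a space as in the statement. Then $c_m=\sum_j\mathsf p_j(m)z_j^m+O(\rho_1^m)$, with $\rho_1<\rho$, finitely many nonzero polynomials $\mathsf p_j$, and distinct $z_j$ with $\max|z_j|=\rho$. For such a sequence there is $j_0$ with $\max_{0\le j\le j_0}c_{m+j}\ge C^{-1}\rho^m$ for all large $m$. As $c_{m+1}\le Cc_m$, this forces $\liminf c_m^{1/m}\ge\rho>1$, a contradiction.
\end{proof}

\begin{thebibliography}{BCS2}

\bibitem[ACW]{ACW} A. Avila, S. Crovisier and A. Wilkinson, \emph{$C^1$ density of stable ergodicity}, Adv. Math. 379 (2021); arXiv:1709.04983.

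\bibitem[Ba]{Ba} V. Baladi, \emph{The quest for the ultimate anisotropic Banach space}, J. Stat. Phys. 166 (2017), 525--557.

\bibitem[BC]{BC} V. Baladi and R. Castorrini, \emph{Thermodynamic formalism for piecewise expanding maps in finite dimension}, arXiv:2304.05910.

\bibitem[BT1]{BT1} V. Baladi and M. Tsujii, \emph{Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms}, Ann. Inst. Fourier 57 (2007), 127--154.

\bibitem[BT2]{BT2} V. Baladi and M. Tsujii, \emph{Dynamical determinants and spectrum for hyperbolic diffeomorphisms}, Contemp. Math. 469 (2008), 29--68.

\bibitem[BKL]{BKL} M. Blank, G. Keller and C. Liverani, \emph{Ruelle--Perron--Frobenius spectrum for Anosov maps}, Nonlinearity 15 (2002), 1905--1973.

\bibitem[Bo]{Bo} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem[Bu]{Bu} D. Burguet, \emph{A proof of Yomdin--Gromov's algebraic lemma}, Israel J. Math. 168 (2008), 291--316.

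\bibitem[Bz1]{Bz1} J. Buzzi, \emph{Intrinsic ergodicity of smooth interval maps}, Israel J. Math. 100 (1997), 125--161.

\bibitem[Bz2]{Bz2} J. Buzzi, \emph{Dimensional entropies and semi-uniform hyperbolicity}, in New Trends in Mathematical Physics, Springer, 2009; arXiv:1102.0612.

\bibitem[BCS1]{BCS1} J. Buzzi, S. Crovisier and O. Sarig, \emph{Continuity properties of Lyapunov exponents for surface diffeomorphisms}, Invent. Math. 230 (2022), 767--849.

\bibitem[BCS2]{BCS2} J. Buzzi, S. Crovisier and O. Sarig, \emph{Strong positive recurrence and exponential mixing for diffeomorphisms}, arXiv:2501.07455.

\bibitem[DL]{DL} M. Demers and C. Liverani, \emph{Stability of statistical properties in two-dimensional piecewise hyperbolic maps}, Trans. Amer. Math. Soc. 360 (2008), 4777--4814.

\bibitem[GL1]{GL1} S. Gou\"ezel and C. Liverani, \emph{Banach spaces adapted to Anosov systems}, Ergodic Theory Dynam. Systems 26 (2006), 189--217.

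\bibitem[GL2]{GL2} S. Gou\"ezel and C. Liverani, \emph{Compact locally maximal hyperbolic sets for smooth maps: fine statistical properties}, J. Differential Geom. 79 (2008), 433--477.

\bibitem[Gr]{Gr} M. Gromov, \emph{Entropy, homology and semialgebraic geometry}, Ast\'erisque 145--146 (1987), 225--240.

\bibitem[Ha]{Ha} P. Haj\l asz, \emph{Sobolev spaces on an arbitrary metric space}, Potential Anal. 5 (1996), 403--415.

\bibitem[Ho]{Ho} L. H\"ormander, \emph{The boundary problems of physical geodesy}, Arch. Rational Mech. Anal. 62 (1976), 1--52.

\bibitem[Ki]{Ki} A. Yu. Kitaev, \emph{Fredholm determinants for hyperbolic diffeomorphisms of finite smoothness}, Nonlinearity 12 (1999), 141--179.

\bibitem[LY]{LY} C. Luo and D. Yang, \emph{Strong positive recurrence for potential and exponential mixing of equilibrium states of surface diffeomorphisms}, arXiv:2602.04275.

\bibitem[Ne]{Ne} S. Newhouse, \emph{Continuity properties of entropy}, Ann. of Math. 129 (1989), 215--235.

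\bibitem[Nu]{Nu} R. Nussbaum, \emph{The radius of the essential spectrum}, Duke Math. J. 37 (1970), 473--478.

\bibitem[TZ]{TZ} M. Tsujii and Z. Zhang, \emph{Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow}, arXiv:2604.18891.

\bibitem[Wa]{Wa} P. Walters, \emph{An introduction to ergodic theory}, Springer, 1982.

\bibitem[Yo]{Yo} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987), 285--300.

\end{thebibliography}

\end{document}
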